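\documentclass[11pt,oneside]{amsart}
\usepackage[margin=25mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newcommand{\CC}{\mathbb C}\newcommand{\EE}{\mathbb E}\newcommand{\GG}{\mathbb G}
\newcommand{\II}{\mathbb I}\newcommand{\MM}{\mathbb M}\newcommand{\NN}{\mathbb N}
\newcommand{\PP}{\mathbb P}\newcommand{\QQ}{\mathbb Q}\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\calA}{\mathcal A}\newcommand{\calE}{\mathcal E}\newcommand{\calG}{\mathcal G}
\newcommand{\calH}{\mathcal H}\newcommand{\calI}{\mathcal I}\newcommand{\calR}{\mathcal R}
\newcommand{\ex}{\mathbf e}\newcommand{\bb}{\mathbf b}\newcommand{\one}{\mathbf 1}
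\newcommand{\mart}{\mathfrak f}\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\LL}{LL}\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Optimal oscillation for singular Radon operators]{Optimal oscillation estimates for truncated singular Radon operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen the oscillation inequality for discrete and continuous truncated singular Radon operators on $L^p$, $p\in(1,\infty)$, by moving the supremum over sequences inside the norm. For $M$ sequences of length $N$ the cost is $(\log\log\min\{N,\log M\})^{1/2}$, and this is optimal. More generally, the best constant for the variation measured in any symmetric sequence norm is comparable to the expected variation of Brownian motion. We also prove that the range of $p$ is optimal in the discrete setting: the discrete Hilbert transforms along $n^3$ and along $(n,n^2)$, among others, are not of weak type $(1,1)$.
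\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The aim of this paper is to find the optimal form of the oscillation inequality for truncated singular Radon operators, and to show that the discrete inequality has no weak type analogue at $p=1$.

Fix $k\in\NN$ and a finite nonempty set $\Gamma\subset\NN_0^k\setminus\{0\}$. Write $(y)^\Gamma:=(y^\gamma:\gamma\in\Gamma)\in\RR^\Gamma$ for the canonical polynomial mapping. Let $\Omega$ be an open convex subset of the unit ball of $\RR^k$ containing the origin, and put $\Omega_t:=t\Omega$. We consider kernels $K\colon\RR^k\setminus\{0\}\to\CC$ such that, for some $\sigma\in(0,1]$,
\begin{equation}\label{kernel}
|K(x)|\lesssim|x|^{-k},\qquad \int_{\Omega_t\setminus\Omega_s}K=0,\qquad |K(x)-K(x+y)|\lesssim|y|^\sigma|x|^{-k-\sigma}
\end{equation}
whenever $0<s<t$ and $|y|\le|x|/2$. The discrete and continuous truncated singular Radon operators, on $\ZZ^\Gamma$ and $\RR^\Gamma$ respectively, are
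\[
H_tf(x):=\sum_{y\in\Omega_t\cap\ZZ^k\setminus\{0\}}f(x-(y)^\Gamma)K(y),\qquad
\calH_tf(x):={\rm p.v.}\int_{\Omega_t}f(x-(y)^\Gamma)K(y)\dd y.
\]
Their limits as $t\to\infty$ are denoted by $H$ and $\calH$.

Let $\mathfrak S_N$ be the set of increasing sequences in $\RR_+$ with at most $N+1$ terms. For $I\in\mathfrak S_N$ put
\[
O_I^2(a_t):=\Big(\sum_j\sup_{I_j\le t\le I_{j+1}}|a_t-a_{I_j}|^2\Big)^{1/2}.
\]
Our operators are left-continuous in $t$, so half-open intervals would give the same quantity. S{\l}omian \cite{Sl} proved that for $p\in(1,\infty)$
\begin{equation}\label{slomian}
\sup_{N\in\NN}\sup_{I\in\mathfrak S_N}\|O_I^2(H_tf)\|_{\ell^p(\ZZ^\Gamma)}\lesssim\|f\|_{\ell^p(\ZZ^\Gamma)},
\end{equation}
and likewise for $\calH_t$. In our first result the sequence may depend on the point $x$. We write $\LL(x):=\log\log(x+e^e)$.

\begin{theorem}\label{Thm1}
Let $p\in(1,\infty)$. For every $N\in\NN$ and every nonempty, possibly infinite, family $\calI\subseteq\mathfrak S_N$,
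\begin{equation}\label{main1}
\big\|\sup_{I\in\calI}O_I^2(H_tf)\big\|_{\ell^p(\ZZ^\Gamma)}\lesssim\LL\big(\min\{N,\log\#\calI\}\big)^{1/2}\|f\|_{\ell^p(\ZZ^\Gamma)}.
\end{equation}
The implied constant does not depend on $N$, $\calI$ or $f$. The same holds for $\calH_t$ on $L^p(\RR^\Gamma)$.
\end{theorem}

The case $\#\calI=1$ is \eqref{slomian}. The case $\calI=\mathfrak S_N$ belongs to a general principle. Call a norm $\|\cdot\|_E$ on finitely supported real sequences \emph{symmetric} if it is invariant under permutations and changes of sign. With $B$ a standard Brownian motion, define
\[
V^E(a_t):=\sup_{t_0<\dots<t_n}\big\|(|a_{t_j}-a_{t_{j-1}}|)_{j=1}^n\big\|_E,\qquad \beta(E):=\EE\,V^E(B_t:t\in[0,1]).
\]
For $E=\ell^r$ this is the $r$-variation $V^r$.

\begin{theorem}\label{Thm2}
Let $p\in(1,\infty)$. For every symmetric norm $E$,
\begin{equation}\label{main2}
\|V^E(H_tf)\|_{\ell^p(\ZZ^\Gamma)}\lesssim\beta(E)\|f\|_{\ell^p(\ZZ^\Gamma)},
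\end{equation}
with a constant independent of $E$ and $f$. The same holds for $\calH_t$ on $L^p(\RR^\Gamma)$.
\end{theorem}

Let $N_\lambda(a_t)$ be the supremum of those $n$ for which there are $t_0<\dots<t_n$ with all $|a_{t_j}-a_{t_{j-1}}|\ge\lambda$.

\begin{corollary}\label{Cor}
For $p\in(1,\infty)$ and $r\in(2,3]$ we have, for $H_t$ and also for $\calH_t$,
\begin{align}
\Big\|\sup_{N\in\NN}\LL(N)^{-1/2}\sup_{I\in\mathfrak S_N}O^2_I(H_tf)\Big\|_p&\lesssim\|f\|_p,\label{corO}\\
\Big\|\sup_{\lambda>0}\lambda N_\lambda(H_tf)^{1/2}\Big\|_p&\lesssim\|f\|_p,\label{corJ}\\
\|V^r(H_tf)\|_p&\lesssim\Big(\log\frac r{r-2}\Big)^{1/2}\|f\|_p.\label{corV}
\end{align}
\end{corollary}

By Calder\'on's transference principle \cite{Cald}, these bounds hold for every measure-preserving action of $\ZZ^\Gamma$ on a $\sigma$-finite space. A polynomial mapping $\mathcal P\colon\ZZ^k\to\ZZ^d$ with integer coefficients and $\mathcal P(0)=0$ is a linear image of a canonical one. Hence the bounds also hold for the discrete and ergodic singular operators along $\mathcal P$, uniformly in its coefficients.

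We say that $(K,\Gamma)$ is \emph{non-degenerate} if $K$ is homogeneous of degree $-k$ and
\begin{equation}\label{nondeg}
\int_{|y|=1}\sgn(y^{\gamma_0})K(y)\dd S(y)\ne0\qquad\text{for some }\gamma_0\in\Gamma.
\end{equation}
One example is $K(y)=1/y$ when $k=1$ and $\Gamma$ contains an odd number. Another is the Riesz kernel $y_1|y|^{-k-1}$ when $y_1$ is among the monomials. In both, $\Omega$ can be the unit ball.

\begin{theorem}\label{Thm3}
Let $(K,\Gamma)$ be non-degenerate and let $p\in(1,\infty)$.
\begin{enumerate}
\item The best constant in \eqref{main2} is comparable to $\beta(E)$. In particular, no such inequality holds if $\beta(E)=\infty$, and the growth in \eqref{corV} is optimal.
\item For all $N,M\in\NN$ there is $\calI\subseteq\mathfrak S_N$ with $\#\calI\le M$ for which the best constant in \eqref{main1} is $\gtrsim\LL(\min\{N,\log M\})^{1/2}$.
\end{enumerate}
\end{theorem}

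Our last theorem concerns $p=1$. There even the untruncated operator fails.

\begin{theorem}\label{Thm4}
Let $(K,\Gamma)$ be non-degenerate, and suppose that one of the monomials $y^\gamma$, $\gamma\in\Gamma$, has the form $y_i^d$ with $d\ge2$. Then $H$ is not of weak type $(1,1)$ on $\ZZ^\Gamma$. Consequently, \eqref{slomian} has no weak type $(1,1)$ analogue, even for $N=1$.

Moreover, if $1$ and the coordinates of $\vartheta\in\RR^\Gamma$ are linearly independent over $\QQ$, then there is $F\in L^1(\TT)$ such that
\[
\sup_{t>0}\Big|\sum_{y\in\Omega_t\cap\ZZ^k\setminus\{0\}}F(z+\vartheta\cdot(y)^\Gamma)K(y)\Big|=\infty\qquad\text{for almost every }z\in\TT.
\]
\end{theorem}

For $k=1$ this gives a complete answer for the Hilbert kernel. The operator $f\mapsto\sum_{n\ne0}f(x-(n)^\Gamma)/n$ is of weak type $(1,1)$ if and only if $\Gamma=\{1\}$ or all elements of $\Gamma$ are even, in which case it vanishes. We do not decide the weak type $(1,1)$ problem for the continuous operator $\calH$, or for the discrete operator along an arbitrary polynomial such as $n^3+n$.

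\subsection{Historical background}
Oscillation seminorms entered ergodic theory through the work of Bourgain \cite{B2,B3}. Uniform oscillation inequalities were proved for martingales and Birkhoff averages in \cite{JKRW}, for the Hilbert transform in \cite{CJRW}, and for polynomial averages in \cite{MSS}. The survey \cite{MSzW} describes this development.

The $\ell^p$-boundedness of $H$ is due to Ionescu and Wainger \cite{IW}. Besides \eqref{slomian}, the strongest estimates for $H_t$ known to us are the following two. Mirek, Stein and Trojan \cite{MST} proved the $r$-variation inequality with constant $r/(r-2)$. Mirek, Stein and Zorin-Kranich \cite{MSZ3} proved the jump inequality, that is, \eqref{corJ} with the supremum outside the norm. For $\calH_t$ see \cite{JSW,MSZ2}. Taking $r=2+1/\log N$ in the first result gives \eqref{main1} with the factor $\log N$. For martingales, the constant $(r/(r-2))^{1/2}$ is recorded in \cite{ZK}.

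The iterated logarithm comes from Taylor's theorem \cite{Tay} on the exact variation of Brownian motion. Random walk analogues are due to Qian \cite{Q} and to Lewko and Lewko \cite{LL}. Comparing the variation of a martingale with that of Brownian motion is an old idea, see \cite{Lep}.

Our upper bounds use \eqref{slomian} as an input, through its consequence \eqref{square}, so they are not a new proof of it. The discrete argument follows the outline of \cite{MSZ3,Sl}, with Bourgain's highly divisible moduli \cite{B2} in place of the Ionescu--Wainger denominators. The continuous argument uses the decomposition of \cite{DR,JSW} and Rota's dilation \cite{Rota}.

At $p=1$, Buczolich and Mauldin \cite{BM} showed that ergodic averages along the squares may diverge, and LaVictoire \cite{LaV} treated all higher powers. These results concern maximal functions of positive operators. We know of no earlier counterexample for an untruncated discrete Hilbert transform along a polynomial. From \cite{BM,LaV} we take the idea of thickening the set of power residues and of nesting constructions at separated scales. The random signs in Section~\ref{sec:weak} are produced as in Bourgain's proof \cite{B83} that the Hilbert transform controls martingale transforms.

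\section{Preliminaries}
\subsection{Basic notation}
Implied constants may depend on $p,k,\Gamma,\Omega$ and $K$. The letter $\delta$ stands for a small positive constant that may change from line to line. We put $\ex(z):=e^{2\pi iz}$ and $t^A\xi:=(t^{|\gamma|}\xi_\gamma:\gamma\in\Gamma)$, where $|\gamma|=\gamma_1+\dots+\gamma_k$. Points of $\TT^\Gamma$ are represented in $[-1/2,1/2)^\Gamma$.

\subsection{Fourier multipliers}
The Fourier transform is taken with the kernel $\ex(x\cdot\xi)$, and $T[\mathfrak m]$ is the operator with multiplier $\mathfrak m$. Thus $H_t=T[m_t]$ and $\calH_t=T[\Psi_t]$, where
\[
m_t(\xi):=\sum_{y\in\Omega_t\cap\ZZ^k\setminus\{0\}}\ex(\xi\cdot(y)^\Gamma)K(y),\qquad \Psi_t(\xi):={\rm p.v.}\int_{\Omega_t}\ex(\xi\cdot(y)^\Gamma)K(y)\dd y.
\]
For $R\le s\le t\le2R$ we have
\begin{equation}\label{psi}
|\Psi_t(\xi)-\Psi_s(\xi)|\lesssim\frac{t-s}R\min\{1,|R^A\xi|\},\qquad|\Psi_t(\xi)-\Psi_s(\xi)|\lesssim|R^A\xi|^{-\delta}.
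\end{equation}
The first bound follows from \eqref{kernel}. The second is van der Corput's estimate \cite[Appendix B]{MSZ2}. Using $\sum|c_j|^2\le\max|c_j|\sum|c_j|$ on each dyadic interval and summing, we get
\begin{equation}\label{psivar}
V^2(\Psi_t(\xi):t\ge R)\lesssim\min\{1,|R^A\xi|^{-\delta}\}.
\end{equation}
By \eqref{psi}, each $\Psi_t$ is continuous and vanishes at $0$, the $\Psi_t$ are uniformly bounded, and $\Psi_\infty:=\lim_{t\to\infty}\Psi_t$ is continuous away from $0$.

If $\rho\in\QQ^\Gamma/\ZZ^\Gamma$ has least common denominator $q$, then by \cite[Lemma 4.14]{MSZ3}
\begin{equation}\label{gauss}
G(\rho):=q^{-k}\sum_{y\in\{1,\dots,q\}^k}\ex(\rho\cdot(y)^\Gamma)=O(q^{-\delta}).
\end{equation}

\subsection{Known inequalities}
From \eqref{slomian} we need only that, for all $p\in(1,\infty)$ and uniformly over increasing sequences $(t_j)$,
\begin{equation}\label{square}
\Big\|\Big(\sum_j|H_{t_{j+1}}f-H_{t_j}f|^2\Big)^{1/2}\Big\|_p\lesssim\|f\|_p,
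\end{equation}
together with the same bound for $\calH_t$. In particular, $\calH$ is bounded on $L^p$.

The Rademacher--Menshov inequality \cite[Lemma 2.5]{MSZ2} states that
\begin{equation}\label{RM}
V^2(a_j:0\le j\le2^n)\le\sqrt2\sum_{u=0}^n\Big(\sum_{0\le j<2^{n-u}}|a_{(j+1)2^u}-a_{j2^u}|^2\Big)^{1/2}.
\end{equation}
If the index set is partitioned into intervals $J$, then clearly
\begin{equation}\label{split}
V^2(a_t)^2\lesssim\sum_J\Big(V^2(a_t:t\in J)^2+\sup_{t\in J}|a_t|^2\Big).
\end{equation}

\emph{Weyl's inequality} \cite[Theorem A.1]{MSZ3}. Let $\varepsilon>0$. Suppose that for some $\gamma\in\Gamma$ there is a reduced fraction $a/q$ with $|\xi_\gamma-a/q|\le q^{-2}$ and $R^\varepsilon\le q\le R^{|\gamma|-\varepsilon}$. Then the sum of $\ex(\xi\cdot(y)^\Gamma)$ over the lattice points of any convex subset of $\{|y|<2R\}$ is $O(R^{k-\delta})$, with $\delta$ depending on $\varepsilon$.

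\emph{The sampling principle} \cite[Corollary 2.1]{MSW}. Let $Q\in\NN$, and let $\mathfrak m$ be supported in $Q^{-1}[-1/2,1/2)^\Gamma$ with values in a finite-dimensional normed space $Y$. Then the norm of the multiplier $\sum_{a\in\ZZ^\Gamma}\mathfrak m(\xi-a/Q)$ from $\ell^p$ to $\ell^p(Y)$ is at most $C_\Gamma$ times the norm of $\mathfrak m$ from $L^p$ to $L^p(Y)$.

\subsection{Admissible seminorms}
Let $\II\subset\RR_+$ be finite. A seminorm $X$ on $\CC^\II$ is \emph{$\Lambda$-admissible} for the exponent $p$ if $X\le\Lambda V^2$ and
\begin{equation}\label{adm}
\|X(\mart_{\psi(t)}:t\in\II)\|_p\le\Lambda\sup_{s\ge0}\|\mart_s\|_p
\end{equation}
for every continuous real martingale $(\mart_s)_{s\ge0}$ and every nonincreasing $\psi\colon\II\to[0,\infty)$. The next three propositions hold for all $p\in(1,\infty)$, with constants independent of $\II$.

\begin{proposition}\label{PropM}
If $\beta(E)<\infty$, then $V^E$ is $C\beta(E)$-admissible. If $\calI$ is a finite family of sequences in $\II$, then $\max_{I\in\calI}O_I^2$ is $C\LL(\log\#\calI)^{1/2}$-admissible.
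\end{proposition}

\begin{proposition}\label{PropC}
If $X$ is $\Lambda$-admissible and $\varphi\colon\II\to\RR_+$ is nondecreasing, then $\|X(\calH_{\varphi(t)}f)\|_p\lesssim\Lambda\|f\|_p$.
\end{proposition}

\begin{proposition}\label{PropD}
If $X$ is $\Lambda$-admissible, then $\|X(H_tf)\|_p\lesssim\Lambda\|f\|_p$.
\end{proposition}

Let $c^*$ be the decreasing rearrangement of $|c|$. We use the symmetric norms
\[
\|c\|_{E_N}:=\Big(\sum_{j\le N}(c_j^*)^2\Big)^{1/2},\qquad\|c\|_{E_*}:=\sup_N\frac{\|c\|_{E_N}}{\LL(N)^{1/2}},\qquad\|c\|_{2,\infty}:=\sup_nn^{-1/2}\sum_{j\le n}c_j^*.
\]

\begin{lemma}\label{LemB}
The numbers $\beta(E_*)$ and $\beta(\ell^{2,\infty})$ are finite, and $\beta(\ell^r)\simeq(\log\frac r{r-2})^{1/2}$ for $r\in(2,3]$. Moreover,
\begin{equation}\label{walk}
\EE\,V^2(B_{j/n}:0\le j\le n)\gtrsim\LL(n)^{1/2},\qquad n\in\NN.
\end{equation}
\end{lemma}

By monotone convergence it suffices to prove the upper bounds with $t$ in a finite set. So the three propositions give Theorem~\ref{Thm2}, and also Theorem~\ref{Thm1} when $\log\#\calI\le N$. Since
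\[
\sup_{I\in\mathfrak S_N}O_I^2\le V^{E_N}\le\LL(N)^{1/2}V^{E_*}\qquad\text{and}\qquad\lambda N_\lambda^{1/2}\le V^{\ell^{2,\infty}},
\]
Theorem~\ref{Thm2} and Lemma~\ref{LemB} give the rest of Theorem~\ref{Thm1} and Corollary~\ref{Cor}.

Section~\ref{sec:disc} deduces Proposition~\ref{PropD} from Propositions~\ref{PropM} and~\ref{PropC}. Those two and Lemma~\ref{LemB} are proved in Section~\ref{sec:cont}, independently of Section~\ref{sec:disc}.

\section{Proof of the discrete estimates}\label{sec:disc}
Put $D_i:=2^{2^i}$ and $Q_i:=\lfloor2^{i/2}\rfloor!$. Fix $i_0\ge4$ such that $Q_i\le D_i^{1/5}$ for all $i\ge i_0$.

\subsection{Minor and major arcs}
We say that $\xi$ is \emph{$i$-major with centre $\rho$} if $\rho$ is rational with denominator at most $D_i^{1/5}$ and $|\xi-\rho|_\infty\le D_i^{-9/10}$. The centre is unique, because two such fractions are at distance at least $D_i^{-2/5}$.

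\begin{lemma}\label{arcs}
Let $i\ge i_0$ and $s,t\in[D_i,D_{i+1}]$. If $\xi$ is $i$-major with centre $\rho$, then
\[
m_t(\xi)-m_s(\xi)=G(\rho)(\Psi_t-\Psi_s)(\xi-\rho)+O(D_i^{-\delta}).
\]
If $\xi$ is not $i$-major, then $m_t(\xi)-m_s(\xi)=O(D_i^{-\delta})$.
\end{lemma}
\begin{proof}
By dyadic summation it suffices to take $s,t\in[R,2R]\subset[D_i,D_{i+1}]$ and to obtain the error $O(R^{-\delta})$.

Suppose first that there is $\rho$ with denominator $q\le R^{1/10}$ and $|R^A(\xi-\rho)|_\infty\le R^{1/10}$. Then $\xi$ is $i$-major with centre $\rho$. Tile $\RR^k$ by cubes of side $q$. On a cube that meets $\Omega_t\setminus\Omega_s$, the function $\ex((\xi-\rho)\cdot(y)^\Gamma)K(y)$ varies by $O(R^{-k-\delta})$. The cubes that meet $\partial\Omega_s\cup\partial\Omega_t$ have total volume $O(qR^{k-1})$, by convexity. Comparing the sum with the integral on each cube gives the formula.

Suppose now that there is no such $\rho$. Put $\varepsilon:=1/(10\,\#\Gamma)$. Dirichlet's principle gives reduced fractions with $q_\gamma\le R^{|\gamma|-\varepsilon}$ and $|\xi_\gamma-a_\gamma/q_\gamma|\le q_\gamma^{-1}R^{\varepsilon-|\gamma|}$. By assumption some $q_\gamma$ exceeds $R^\varepsilon$, so Weyl's inequality applies, with an exponent $\delta_0$ say. Cut $\Omega_t\setminus\Omega_s$ by cubes of side $R^{1-\delta_0/(2k)}$ and replace $K$ by a constant on each piece, using \eqref{kernel}. There are $O(R^{\delta_0/2})$ pieces, and each is a difference of two nested convex sets. Hence $m_t(\xi)-m_s(\xi)=O(R^{-\delta})$. If $\xi$ is nevertheless $i$-major, its centre violates one of the two conditions of the first case. The main term is then $O(R^{-\delta})$ too, by \eqref{gauss} or \eqref{psi}.
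\end{proof}

\subsection{The approximating multiplier}
Let $\Sigma_{i_0}:=\{\rho\in\TT^\Gamma:Q_{i_0}\rho=0\}$, and let $\Sigma_r:=\{\rho:Q_r\rho=0,\ Q_{r-1}\rho\ne0\}$ for $r>i_0$. These sets partition the rational points. By \eqref{gauss}, $|G|\lesssim2^{-\delta r}$ on $\Sigma_r$.

Choose a smooth $\eta$ that equals $1$ on $\{|\xi|_\infty\le1/8\}$ and is supported in $\{|\xi|_\infty\le1/4\}$. Choose a smooth $\tilde\eta$ that equals $1$ on the support of $\eta$ and is supported in $\{|\xi|_\infty<1/2\}$. Define
\[
L^r_t(\xi):=\sum_{\rho\in\Sigma_r}G(\rho)\,\eta(Q_r(\xi-\rho))\,\big(\Psi_{\max\{t,D_r\}}-\Psi_{D_r}\big)(\xi-\rho),\qquad L_t:=\sum_{r\ge i_0}L_t^r.
\]
The last sum is finite for each $t$.

\begin{lemma}\label{model}
If $X$ is $\Lambda$-admissible and $\varphi\colon\II\to\RR_+$ is nondecreasing, then $\|X(T[L_{\varphi(t)}]f)\|_p\lesssim\Lambda\|f\|_p$.
\end{lemma}
\begin{proof}
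We have $L_t^r=\mu_rv_t^r$, where
\[
\mu_r(\xi):=\sum_{\rho\in\Sigma_r}G(\rho)\tilde\eta(Q_r(\xi-\rho)),\qquad v_t^r(\xi):=\sum_{Q_r\rho=0}\eta(Q_r(\xi-\rho))\big(\Psi_{\max\{t,D_r\}}-\Psi_{D_r}\big)(\xi-\rho).
\]
Apply Proposition~\ref{PropC} with the time change $\max\{\varphi(t),D_r\}$, and then the sampling principle with $Y$ the quotient of $\CC^\II$ by the null space of $X$. This gives $\|X(T[v^r_{\varphi(t)}]f)\|_p\lesssim\Lambda\|f\|_p$, uniformly in $r$.

On the set $\{Q_r\rho=0\}$, the function $G$ is the Fourier transform of a probability measure on $(\ZZ/Q_r\ZZ)^\Gamma$. So is the indicator of the subgroup $\{Q_{r-1}\rho=0\}$. Hence $G\one_{\Sigma_r}$ is the Fourier transform of a measure $\nu$ of total variation at most $2$. The kernel of $T[\mu_r]$ is $\nu(x\bmod Q_r)\,\check{\tilde\eta}(x/Q_r)$, and its $\ell^1$ norm is $O(1)$. Also $\|\mu_r\|_\infty\lesssim2^{-\delta r}$. By interpolation $\|T[\mu_r]\|_{p\to p}\lesssim2^{-\delta r}$, and we sum over $r$.
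\end{proof}

\subsection{The error term}
Put $p_0:=\min\{p,2\}$ and fix $b\in\NN$ with $b(p_0-1)>1$. Let
\[
\MM_i:=\{2^{2^i+j2^{-bi}}:0\le j\le2^{(b+1)i}\}\subset[D_i,D_{i+1}],\qquad\calE_t:=m_t-L_t.
\]

\begin{lemma}\label{error}
For $i\ge i_0$ we have
\[
\sup_\xi V^2(\calE_t(\xi):t\in\MM_i)\lesssim2^{-\delta i}\qquad\text{and}\qquad\|V^2(T[\calE_t]f:t\in\MM_i)\|_p\lesssim2^{-\delta i}\|f\|_p.
\]
\end{lemma}
\begin{proof}
Fix $\xi$. For $t\in\MM_i$ only the indices $r\le i$ contribute to $L_t(\xi)$, each through at most one fraction $\rho$. These fractions have denominators at most $D_i^{1/5}$. By \eqref{psivar}, those with $|\xi-\rho|_\infty>D_i^{-9/10}$ contribute $O(iD_i^{-\delta})$ to the variation. The error terms of Lemma~\ref{arcs} contribute $O(\#\MM_i\,D_i^{-\delta})$. If $\xi$ is not $i$-major, nothing else remains.

Suppose that $\xi$ is $i$-major with centre $\rho$. If $Q_i\rho=0$, then $\rho\in\Sigma_r$ for exactly one $r\le i$, and $\eta(Q_r(\xi-\rho))=1$. The corresponding term of $L_t$ then cancels the main term of Lemma~\ref{arcs}. If $Q_i\rho\ne0$, the denominator of $\rho$ exceeds $2^{i/2}$, and the main term has variation $O(2^{-\delta i})$ by \eqref{gauss} and \eqref{psivar}. This proves the first bound.

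By \eqref{RM}, $V^2(T[\calE_t]f:t\in\MM_i)$ is dominated by $O(i)$ square functions of increments along fixed sequences in $\MM_i$. Each has norm $O(2^{-\delta i})$ on $\ell^2$, by Plancherel's theorem and the first bound. Each has norm $O(1)$ on every $\ell^q$, $1<q<\infty$. Indeed, for $m_t$ this is \eqref{square}. For $L_t$ it is Lemma~\ref{model}, since such a square function is $O(1)$-admissible by Proposition~\ref{PropM} with $\#\calI=1$. Interpolation gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropD}]
Let $\varphi(t)$ be the largest point of $\bigcup_{i\ge i_0}\MM_i$ not exceeding $\max\{t,D_{i_0}\}$, and write
\[
H_tf=T[L_{\varphi(t)}]f+T[\calE_{\varphi(t)}]f+(H_tf-H_{\varphi(t)}f).
\]
Lemma~\ref{model} handles the first term. For the other two we use $X\le\Lambda V^2$. The second term is handled by Lemma~\ref{error}, since consecutive sets $\MM_i$ share an endpoint.

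For the third term, let $J=[s,s')$ lie between consecutive points of $\MM_i$. On $J$, both its supremum and its variation are bounded by the convolution of $|f|$ with a positive measure of mass
\[
\kappa_J=\sum_{y\in(\Omega_{s'}\setminus\Omega_s)\cap\ZZ^k}|K(y)|\lesssim\frac{s'-s+1}s\lesssim2^{-bi}.
\]
Here we used that the unit cubes centred at these lattice points lie in $\Omega_{s'+C}\setminus\Omega_{s-C}$. The initial interval $(0,D_{i_0})$ has $\kappa_J=O(1)$. By \eqref{split}, the $\ell^p$ norm of the variation of the third term is $\lesssim(\sum_J\kappa_J^{p_0})^{1/p_0}\|f\|_p$. The sum is $\lesssim1+\sum_i2^{(b+1)i-bp_0i}<\infty$.
\end{proof}

\subsection{The multiplier of $H$}
The following by-product is needed for the lower bounds. Results of this kind go back to Arkhipov and Oskolkov \cite{AO}.

\begin{lemma}\label{cont}
The multipliers $m_{D_i}$ converge pointwise and boundedly to the multiplier $m$ of $H$. It is continuous at every point with an irrational coordinate. At a rational point $\rho$,
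\[
m(\rho+\theta)=m(\rho)+G(\rho)\Psi_\infty(\theta)+o(1)\qquad\text{as }\theta\to0.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{error}, the continuous functions $\calE_{D_i}$ converge uniformly. We have $|L_t^r|\lesssim2^{-\delta r}$ for all $t$, and $L^r_t\to L^r_\infty$ pointwise. So $m$ is the sum of a continuous function and the uniformly convergent series $\sum_rL_\infty^r$. The function $L_\infty^r$ is continuous off $\Sigma_r$. For $\rho\in\Sigma_r$ and small $\theta$ it satisfies $L^r_\infty(\rho+\theta)=G(\rho)(\Psi_\infty-\Psi_{D_r})(\theta)$, and it vanishes at $\rho$.
\end{proof}

\section{Proof of the continuous estimates}\label{sec:cont}
\subsection{Brownian motion and martingales}
By Fernique's theorem and the equivalence of Gaussian moments \cite[Chapter 3]{LT}, if $V^E(B_t:t\in[0,1])$ is almost surely finite, then $\beta(E)<\infty$ and
\begin{equation}\label{fernique}
\|V^E(B_t:t\in[0,1])\|_q\lesssim_q\beta(E),\qquad1\le q<\infty.
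\end{equation}

\begin{proof}[Proof of Lemma~\ref{LemB}]
Taylor's theorem \cite{Tay} says that, almost surely, the sums $\sum_jc_j^2/\LL(1/|c_j|)$ are bounded as $(c_j)$ runs over the increments of $B$ along all partitions of $[0,1]$. Separating the increments smaller than $1/N$ gives
\[
\|c\|_{E_N}^2\le1+\LL(N)\sum_jc_j^2/\LL(1/|c_j|).
\]
Hence $\beta(E_*)<\infty$.

Let $\tau_0=0$, and let $\tau_{j+1}$ be the first time after $\tau_j$ at which $|B_t-B_{\tau_j}|=\lambda/2$. Put $n_\lambda:=\max\{j:\tau_j\le1\}$. If $|B_t-B_s|\ge\lambda$, then $(s,t]$ contains some $\tau_j$. So a partition of $[0,1]$ has at most $n_\lambda$ increments of size at least $\lambda$. With $\tau$ the exit time of $B$ from $(-1,1)$, Markov's inequality gives $\PP(n_\lambda\ge n)\le e^{4/\lambda^2}(\EE e^{-\tau})^n$. By the Borel--Cantelli lemma along $\lambda=2^{-l}$, we get $\sup_{\lambda\le1}\lambda^2n_\lambda<\infty$ almost surely. Thus $c_j^*\le C(\omega)j^{-1/2}$ for all partitions, and $\beta(\ell^{2,\infty})<\infty$.

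Take $N=\lceil\exp((r-2)^{-2})\rceil$. Then $\sum_{j>N}j^{-r/2}\lesssim1$, so $\|c\|_r\le\|c\|_{E_N}+C\|c\|_{2,\infty}$. This gives the upper bound for $\beta(\ell^r)$.

By \cite{LL}, the Gaussian random walk satisfies $V^2(B_j:0\le j\le n)^2\sim2n\log\log n$ almost surely. Scaling and Fatou's lemma give \eqref{walk}. On $n+1$ points we have $V^r\ge n^{1/r-1/2}V^2$. The choice $n=\lceil\exp(1/(r-2))\rceil$ gives the lower bound for $\beta(\ell^r)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropM}]
Clearly $O_I^2\le V^2$. Given $c$ with $\|c\|_2=1$, partition $[0,1]$ into intervals of lengths $c_j^2$. Jensen's inequality gives $\beta(E)\ge\sqrt{2/\pi}\,\|c\|_E$, so $V^E\lesssim\beta(E)V^2$. It remains to prove \eqref{adm}. Let $X$ be either seminorm, and let $\Lambda$ be $\beta(E)$ or $\LL(\log\#\calI)^{1/2}$ accordingly.

\emph{Step 1: time change.} We may assume $\mart_0=0$. By the Dambis--Dubins--Schwarz theorem \cite[Chapter V]{RY}, on an enlarged probability space $\mart_{\psi(t)}=B_{\tau(t)}$. Here $B$ is a Brownian motion for a filtration $(\calG_s)$, and $\tau(t)=\langle\mart\rangle_{\psi(t)}$ are stopping times, nonincreasing in $t$. By the inequalities of Burkholder--Davis--Gundy and Doob, $\tau^*:=\max_t\tau(t)$ satisfies $\|\sqrt{\tau^*}\|_p\lesssim\sup_s\|\mart_s\|_p$.

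For $l\in\ZZ$, let $\tau_l(t)$ be the point of $[2^l,2^{l+1}]$ nearest to $\tau(t)$, and put $Z_l:=2^{-l/2}X(B_{\tau_l(t)})$. Since $B_{\tau(t)}=\sum_l(B_{\tau_l(t)}-B_{2^l})$, we have
\[
X(\mart_{\psi(t)})\le\sum_{l:\,2^l<\tau^*}2^{l/2}Z_l=\sum_{j\ge0}Y_j,\qquad Y_j:=\sum_l2^{l/2}Z_l\one_{\{2^{l+j}<\tau^*\le2^{l+j+1}\}}.
\]
We claim that
\begin{equation}\label{cond}
\EE[Z_l^{2p}\mid\calG_{2^l}]\lesssim\Lambda^{2p}.
\end{equation}
Assume this for now. The terms of $Y_j$ have disjoint supports, and $\{\tau^*>2^l\}\in\calG_{2^l}$. Using $Z_l^p\le a+Z_l^{2p}/a$ with $a=2^{jp/4}\Lambda^p$, we obtain
\[
\EE Y_j^p\lesssim a2^{-jp/2}\EE(\tau^*)^{p/2}+\frac{\Lambda^{2p}}a\sum_l2^{lp/2}\PP(\tau^*>2^l)\lesssim2^{-jp/4}\Lambda^p\,\EE(\tau^*)^{p/2}.
\]
Summing over $j$ gives \eqref{adm}.

\emph{Step 2: proof of \eqref{cond}.} For $X=V^E$ it follows from \eqref{fernique}, independence of increments and scaling.

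For the oscillation, condition on $\calG_{2^l}$ and rescale $[2^l,2^{l+1}]$ to $[0,1]$. Put $n:=1+\lceil\log\#\calI\rceil$. For $I\in\calI$, merge the stopping times $\tau_l(I_j)$ with the grid $\{0,1/n,\dots,1\}$. This gives stopping times $0=s_0\le s_1\le\dots\le1$ with gaps at most $1/n$. Let
\[
S_i:=\sup_{s_i\le s\le s_{i+1}}|B_s-B_{s_i}|,\qquad\Xi_I:=\sum_iS_i^2.
\]
The $j$-th term of $O_I^2$ is an increment of $B$ over a subinterval of $[\tau_l(I_{j+1}),\tau_l(I_j)]$. Cut this subinterval at its first and last grid points, if it has any. This yields a union of grid cells and at most two further pieces, each inside one interval $[s_i,s_{i+1}]$. No such interval is used twice, and at most $n$ of the unions are nonempty. Therefore
\[
Z_l\le V^{E_n}(B_t:t\in[0,1])+3\max_{I\in\calI}\Xi_I^{1/2}.
\]
The first term has $L^{2p}$ norm $O(\LL(n)^{1/2})$, by Lemma~\ref{LemB} and \eqref{fernique}.

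For the second term, let $\tau\le1$ be a stopping time and $S:=\sup_{s\le\tau}|B_s|$. The Burkholder--Davis--Gundy inequality in $L^q$, $q\ge2$, holds with constant $O(\sqrt q)$, see \cite{Dav}. So $\EE S^{2j}\le(Cj)^j\EE\tau$ for all $j\in\NN$. For a small absolute $c>0$ it follows that $\EE(e^{cS^2}-1)\le\EE\tau/2$, and hence
\[
\EE e^{cS^2-\tau}\le\EE(e^{cS^2}-1)+\EE e^{-\tau}\le1.
\]
By scaling and the strong Markov property, $\EE[\exp(cnS_i^2-n(s_{i+1}-s_i))\mid\calG_{s_i}]\le1$. Multiplying these bounds gives $\EE e^{cn\Xi_I}\le e^n$. Since $\#\calI\le e^n$, we get $\EE\exp(cn\max_I\Xi_I)\le e^{2n}$. Jensen's inequality gives $\EE\exp(c\max_I\Xi_I)\le e^2$, which proves \eqref{cond}.
\end{proof}

\subsection{Estimates for the operator $\calH_t$}
Let $\Phi_t(\xi):=\exp(-4\pi^2|t^A\xi|^2)$, and let $[t]$ be the largest integer power of $2$ not exceeding $t$.

\begin{lemma}\label{approx}
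For $p\in(1,\infty)$ we have $\|V^2(\calH_tf+T[\Phi_{[t]}]\calH f:t>0)\|_p\lesssim\|f\|_p$.
\end{lemma}
\begin{proof}
Let $f$ be a test function. For $[t]=2^j$ the function in question equals
\[
\calH f+(\calH_tf-\calH_{2^j}f)+T[\omega_j]f,\qquad\omega_j:=\Psi_{2^j}-(1-\Phi_{2^j})\Psi_\infty.
\]
By \eqref{split} it suffices to bound the $\ell^2$ sums over $j\in\ZZ$ of $V^2(\calH_tf:t\in[2^j,2^{j+1}])$ and of $|T[\omega_j]f|$. Put $x_j:=|2^{jA}\xi|$, so that $x_{j+1}\ge2x_j$.

By \eqref{RM} and continuity in $t$, the first sum is at most $\sqrt2\sum_{u\ge0}\mathcal S_uf$. Here $\mathcal S_u$ is the square function of increments along the partition that divides each $[2^j,2^{j+1}]$ into $2^u$ equal parts. By \eqref{square}, $\mathcal S_u$ is bounded on every $L^q$, $1<q<\infty$, uniformly in $u$. By \eqref{psi}, its squared norm on $L^2$ is
\[
\lesssim\sup_\xi\sum_j\min\{1,x_j\}\min\{2^{-u},x_j^{-\delta}\}\lesssim2^{-u/2}.
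\]
We interpolate and sum over $u$.

For the second sum put $\nu_j:=\Psi_{2^{j+1}}-\Psi_{2^j}$. Then
\[
\omega_j=\sum_{l<0}\Phi_{2^j}\nu_{j+l}-\sum_{l\ge0}(1-\Phi_{2^j})\nu_{j+l}.
\]
For fixed $l$, the square function in $j$ is bounded on every $L^q$ uniformly in $l$. This follows from \eqref{square} and the Fefferman--Stein vector-valued maximal inequality, applied in each coordinate. By \eqref{psi}, the multipliers are $O(2^lx_je^{-x_j^2})$ for $l<0$ and $O(\min\{1,x_j^2\}(2^lx_j)^{-\delta})$ for $l\ge0$. So the $L^2$ norm is $O(2^{-\delta|l|})$. We interpolate and sum over $l$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropC}]
Recall that $X\le\Lambda V^2$ and that $\calH$ is bounded. By Lemma~\ref{approx}, it suffices to show that
\[
\|X(T[\Phi_{\varphi(t)}]g)\|_p\le\Lambda\|g\|_p
\]
for real $g\in L^p$ and every nondecreasing $\varphi$.

Let $W_t:=(B^\gamma_{t^{2|\gamma|}}:\gamma\in\Gamma)$, where the $B^\gamma$ are independent Brownian motions, and let $\phi_t$ be the density of $W_t$. Then
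\[
T[\Phi_t]g(y)=\phi_t*\phi_t*g(y)=\EE\,(\phi_t*g)(y+W_t).
\]
Put $R:=\max\varphi$. For $x\in\RR^\Gamma$ and $0\le s<R$ define
\[
\mart^x_s:=(\phi_{R-s}*g)(x-W_R+W_{R-s})=\EE\big[g(x-W_R)\bigm|W_R-W_{R-s'},\ s'\le s\big].
\]
This is a continuous martingale, which we stop at $R-\min\varphi$. Jensen's inequality, the substitution $x=y+W_R$ and \eqref{adm} give
\[
\int X(T[\Phi_{\varphi(t)}]g(y))^p\dd y\le\int\EE\,X(\mart^x_{R-\varphi(t)})^p\dd x\le\Lambda^p\int\EE|g(x-W_R)|^p\dd x=\Lambda^p\|g\|_p^p.\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{Thm3}}\label{sec:sharp}
Let $\bb_0\in\ZZ^\Gamma$ be the basis vector corresponding to $\gamma_0$ in \eqref{nondeg}. By homogeneity, $\Psi_\infty(\theta\bb_0)$ depends only on the sign of $\theta$. Computing its odd part in polar coordinates gives
\begin{equation}\label{jump}
\Psi_\infty(\theta\bb_0)=c_0+ic_1\sgn\theta\quad(\theta\ne0),\qquad c_1=\frac\pi{2|\gamma_0|}\int_{|y|=1}\sgn(y^{\gamma_0})K(y)\dd S(y)\ne0,
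\end{equation}
for some $c_0\in\CC$.

Let $\GG$ be a compact abelian group with Haar probability measure, and let $\iota\colon\ZZ^\Gamma\to\GG$ be a homomorphism. The \emph{frequency} $\xi_\chi\in\TT^\Gamma$ of a character $\chi$ is defined by $\chi(\iota x)=\ex(\xi_\chi\cdot x)$. We define $T_\iota[\mathfrak m]$ on $L^2(\GG)$ by $T_\iota[\mathfrak m]\chi:=\mathfrak m(\xi_\chi)\chi$. Then $T_\iota[m_t]$ is the ergodic version of $H_t$, so \eqref{main1} and \eqref{main2} transfer to it with the same constants.

Choose the sign so that $c:=c_0\pm ic_1\ne0$. Let $n,u\in\NN$ and $J:=nu$. We can find $t_0<\dots<t_J$ in $\{D_i:i\in\NN\}$ and real $\theta_1,\dots,\theta_J$ of the chosen sign such that
\[
|m_{t_j}(\theta_l\bb_0)-m(0)-c\one_{\{l\le j\}}|\le J^{-2}\qquad\text{for all }j,l.
\]
To see this, choose $t_0,\theta_1,t_1,\theta_2,\dots$ in this order, using Lemma~\ref{cont} and \eqref{jump}. Take $t_0$ so large that $m_{D_i}(0)$ is close to $m(0)$ whenever $D_i\ge t_0$. Take $\theta_l$ so small that $m(\theta_l\bb_0)$ is close to $m(0)+c$, and $m_{t_j}(\theta_l\bb_0)$ is close to $m_{t_j}(0)$ for $j<l$. Take $t_l$ so large that $m_{D_i}(\theta_l\bb_0)$ is close to $m(\theta_l\bb_0)$ whenever $D_i\ge t_l$.

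Let $\GG=\TT^J$, $\iota x=(\theta_lx_{\gamma_0})_{l\le J}$ and $F(z)=J^{-1/2}\sum_l\ex(z_l)$. Then $\|F\|_p\lesssim1$ and
\[
T_\iota[m_{t_j}]F(z)=m(0)F(z)+cJ^{-1/2}\sum_{l\le j}\ex(z_l)+O(J^{-1}).
\]
As $u\to\infty$, the vector $(J^{-1/2}\sum_{l\le ju}\cos2\pi z_l)_{j\le n}$ converges in law to $(B_{j/n}/\sqrt2)_{j\le n}$. Hence the best constant in \eqref{main2} is $\gtrsim\EE V^E(B_{j/n}:0\le j\le n)$. Letting $n\to\infty$ along powers of $2$ proves (1). The claim about \eqref{corV} follows from Lemma~\ref{LemB}.

For (2) take $n:=\max\{1,\min\{N,\lfloor\log_2M\rfloor-1\}\}$. Let $\calI$ consist of the subsequences of $(t_0,t_u,\dots,t_{nu})$ with at least two terms. Then $\calI\subseteq\mathfrak S_N$ and $\#\calI\le M$. Moreover, $\max_{I\in\calI}O_I^2$ dominates the $2$-variation over these $n+1$ points. For large $u$, the lower bound follows from \eqref{walk}. \qed

\section{Proof of Theorem~\ref{Thm4}}\label{sec:weak}
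Let $\bb_1\in\ZZ^\Gamma$ be the basis vector corresponding to the monomial $y_i^d$. It may coincide with $\bb_0$. Suppose, for a contradiction, that
\begin{equation}\label{weak}
\lambda\,\#\{|Hf|>\lambda\}\le C_0\|f\|_{\ell^1}\qquad\text{for all }\lambda>0\text{ and all finitely supported }f.
\end{equation}

\subsection{Transference}
\begin{lemma}\label{transfer}
Let $\GG$ and $\iota$ be as in Section~\ref{sec:sharp}. Suppose that every character in the Fourier expansion of $F\in L^2(\GG)$ has a frequency with an irrational coordinate. Then $\|T_\iota[m]F\|_{L^{1,\infty}(\GG)}\lesssim C_0\|F\|_{L^1(\GG)}$.
\end{lemma}
\begin{proof}
By approximation in $L^2$, we may assume that $F$ is a trigonometric polynomial. For $g\in\GG$ and $\square:=\{1,\dots,R\}^\Gamma$ put $f_g(x):=F(g-\iota x)\one_\square(x)$. By Lemma~\ref{cont}, $m$ is bounded and is continuous at each frequency of $F$. The theorems of Plancherel and Fej\'er therefore give
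\[
\|Hf_g-(T_\iota[m]F)(g-\iota\,\cdot)\one_\square\|_{\ell^2}^2=o(\#\square)\qquad\text{as }R\to\infty,
\]
uniformly in $g$. Apply \eqref{weak} to $f_g$, integrate in $g$, divide by $\#\square$ and let $R\to\infty$.
\end{proof}

\subsection{A dense function and a sparse function}
Equip $\ZZ_q:=\ZZ/q\ZZ$ and $\ZZ_q\times\TT$ with their uniform probability measures. For $g\colon\ZZ_q\to\RR$ put
\[
\calA g(y):=\frac1q\sum_{n\in\ZZ_q}g(y+n^d).
\]
Let $\widetilde g(y,z)$ be the conjugate function of $z\mapsto g(y+\lfloor qz\rfloor)$ on $\TT$. Conjugation is the multiplier $-i\sgn\kappa$, $\kappa\in\ZZ$.

\begin{lemma}\label{gadget}
Let $0<\alpha\le1/100$ and $L,q_0\in\NN$. There are $q$ coprime to $q_0$, a set $S\subset\ZZ_q$, a number $\mu\in[1,1+\alpha^2]$ and functions $u,h\ge0$ on $\ZZ_q$ such that:
\begin{enumerate}
\item[(a)] $S$ is a union of intervals of length $L$;
\item[(b)] $u=\mu^{-1}\one_{S^c}$, $\calA h\ge\mu^{-1}\one_S$ and $\EE(u+h)=1$;
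\item[(c)] the function $W:=\calA(u+h)$ satisfies $\EE\min\{1,\widetilde W^2\}\ge\alpha/20$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $q$ be a product of $\ell$ distinct primes congruent to $1$ modulo $d$. We take $\ell$ large first, and then all the primes large. Let $\calR:=\{-n^d:n\in\ZZ_q^\times\}$. Each element of $\calR$ has $d^\ell$ such representations, so $\calA\one_{\{y\}}\ge d^\ell q^{-1}\one_{y+\calR}$.

Modulo a prime $P\equiv1\pmod d$, the corresponding set has $(P-1)/d$ elements. By the standard bound for Jacobi sums, it meets each nontrivial translate of itself in $P/d^2+O_d(\sqrt P)$ elements. Since $d\ge2$, the Chinese remainder theorem gives $\PP(\calR\cap(\calR+j))\le(2/3)^\ell\PP(\calR)$ for $0<|j|<L$. Put
\[
\varrho:=\PP(\calR+\{1,\dots,L\})\ge L\,\PP(\calR)\big(1-L(2/3)^\ell\big),\qquad J:=\lfloor\alpha d^\ell/L\rfloor.
\]
As $d^\ell\PP(\calR)$ is arbitrarily close to $1$, we can arrange that $J\varrho\ge\alpha-\alpha^2/2$.

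Averaging over all choices of $y_1,\dots,y_J\in\ZZ_q$, we find one for which $S:=\bigcup_j(y_j+\{1,\dots,L\}+\calR)$ satisfies
\[
\PP(S)\ge1-(1-\varrho)^J\ge\alpha-\alpha^2.
\]
The function $qd^{-\ell}\sum_j\one_{y_j+\{1,\dots,L\}}$ has mean at most $\alpha$. Let $h_0$ be the multiple of it with mean $\alpha$. Then $w:=\calA h_0\ge\one_S$, and in particular $\PP(S)\le\alpha$. With $\mu:=1-\PP(S)+\alpha$, $h:=h_0/\mu$ and $u:=\one_{S^c}/\mu$, properties (a) and (b) hold.

Fix $y$. The function $z\mapsto w(y+\lfloor qz\rfloor)+i\widetilde w(y,z)$ is the boundary value of an $H^2$ function on the disc, with nonnegative real part and value $\alpha$ at the origin. The mean value property for its negative exponential gives $\EE(e^{-w}\cos\widetilde w)=e^{-\alpha}$. Since $e^{-w}-1+w\ge e^{-1}\one_S$, we get
\[
2\,\EE\min\{1,\widetilde w^2\}\ge\EE\,e^{-w}(1-\cos\widetilde w)=\EE e^{-w}-e^{-\alpha}\ge\frac{\PP(S)}e-\frac{\alpha^2}2\ge\frac\alpha4.
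\]
The eigenvalues of $\calA$ on nonconstant characters are normalized Gauss sums. They are at most $\alpha$ in modulus once the primes are large. So $\|\widetilde{\calA\one_{S^c}}\|_2\le\alpha$, and therefore
\[
\|\min\{1,|\widetilde W|\}\|_2\ge\mu^{-1}\big(\sqrt{\alpha/8}-\alpha\big)\ge\sqrt{\alpha/20}.\qedhere
\]
\end{proof}

\subsection{The test function}
Fix a small $\alpha>0$ and put $n:=\lfloor\alpha^{-2}\rfloor$. Let $\mathcal V$ be the set of binary words of length less than $n$. Write $a\preceq v$ if $a$ is an initial segment of $v$, possibly $v$ itself.

To each $v\in\mathcal V$ we shall attach a length $L_v$, corresponding data $q_v,S_v,u_v,h_v,W_v$ from Lemma~\ref{gadget}, and a number $\theta_v>0$. The $q_v$ will be pairwise coprime. The $\theta_v$ together with $1$ will be linearly independent over $\QQ$. Let
\[
\GG:=\prod_{v\in\mathcal V}(\ZZ_{q_v}\times\TT),
\]
with coordinates $(y_v,z_v)$, and put $x_v:=y_v+\lfloor q_vz_v\rfloor\in\ZZ_{q_v}$.

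For signs $\epsilon\in\{\pm1\}^{\mathcal V}$, let $\iota_\epsilon\colon\ZZ^\Gamma\to\GG$ send $x$ to the point with $y_v=x\cdot\bb_1$ and $z_v=\epsilon_v\theta_v\,x\cdot\bb_0$. Write $T_\epsilon:=T_{\iota_\epsilon}[m]$. The character $\chi=\prod_v\ex(j_vy_v/q_v+\kappa_vz_v)$ has frequency
\begin{equation}\label{freq}
\rho_\chi+\sum_v\epsilon_v\kappa_v\theta_v\bb_0,\qquad\text{where}\quad\rho_\chi:=\sum_v\frac{j_v}{q_v}\bb_1.
\end{equation}

Put $F_v:=1$ for words of length $n$, and define recursively
\[
F_v:=u_v(x_v)F_{v0}+h_v(x_v)F_{v1},\qquad v\in\mathcal V.
\]
Let $F$ be the function attached to the empty word. By (b) and independence, $F\ge0$ and $\EE F=1$, so $\|F-1\|_1\le2$. Iterating the identity
\[
F_v-1=(u_v+h_v-1)(x_v)+u_v(x_v)(F_{v0}-1)+h_v(x_v)(F_{v1}-1),
\]
we obtain
\[
F-1=\sum_{v\in\mathcal V}U_vP_v,\qquad U_v:=\prod_{a:\,a0\preceq v}u_a(x_a),\qquad P_v:=(u_v+h_v-1)(x_v)\prod_{a:\,a1\preceq v}h_a(x_a).
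\]
The function $U_vP_v$ has mean zero in $z_v$, so all its characters have $\kappa_v\ne0$. By \eqref{freq}, Lemma~\ref{transfer} applies and gives
\begin{equation}\label{upper}
\|T_\epsilon(F-1)\|_{L^{1,\infty}(\GG)}\lesssim C_0\qquad\text{for every }\epsilon.
\end{equation}

\subsection{Choice of the parameters}
Since the moduli are coprime, $G(\rho_\chi)$ is the product of the numbers $G(j_v\bb_1/q_v)$, which are the eigenvalues of $\calA$ in the variables $y_v$. Hence
\begin{equation}\label{Yv}
Y_v:=U_v\sum_\chi ic_1\sgn(\kappa_v)G(\rho_\chi)\widehat{P_v}(\chi)\chi=-c_1\widetilde{W_v}(y_v,z_v)\prod_{a0\preceq v}u_a(x_a)\prod_{a1\preceq v}\calA h_a(x_a).
\end{equation}

\begin{lemma}\label{choice}
The parameters can be chosen so that, for some functions $R_v$ independent of $\epsilon$,
\[
\|T_\epsilon(U_vP_v)-R_v-\epsilon_vY_v\|_{L^2(\GG)}\le2^{-n}/10\qquad\text{for all }v\text{ and }\epsilon.
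\]
\end{lemma}
\begin{proof}
We choose the parameters in a recursively defined order, starting from the empty word. To \emph{process} $v$ means to do the following in turn:
\begin{enumerate}
\item process $v0$;
\item choose $L_v$ and the data of Lemma~\ref{gadget}, with $q_v$ coprime to all earlier moduli;
\item process $v1$;
\item choose $\theta_v$.
\end{enumerate}
Nothing is done for words of length $n$.

When $\theta_v$ is about to be chosen, the function $P_v$ is already determined. The following parameters have not yet been chosen: $\theta_a$ for every proper initial segment $a$ of $v$, and $L_a$ whenever $a0\preceq v$. Call these the \emph{later} parameters.

Let $\varepsilon:=2^{-n}/100$. Take a finite partial sum $P'_v$ of the Fourier series of $P_v$, so close to it that replacing $P_v$ by $P_v'$ changes $T_\epsilon(U_vP_v)$, and also the first expression in \eqref{Yv}, by at most $\varepsilon$ in $L^2$. This can be done regardless of later choices, because $m$ and $G$ are bounded and $0\le U_v\le1$. Let $\varepsilon':=\varepsilon/(1+\sum_\chi|\widehat{P'_v}(\chi)|)$.

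For a character $\chi$ of $P_v'$ put $\xi':=\rho_\chi+\epsilon_v\kappa_v\theta_v\bb_0$. By Lemma~\ref{cont} and \eqref{jump}, every sufficiently small $\theta_v$ satisfies
\begin{equation}\label{first}
\big|m(\xi')-m(\rho_\chi)-G(\rho_\chi)(c_0+ic_1\epsilon_v\sgn\kappa_v)\big|\le\varepsilon'
\end{equation}
for all these $\chi$ and both values of $\epsilon_v$. Fix such a $\theta_v$, rationally independent of $1$ and the earlier ones. Then $m$ is continuous at each of the finitely many points $\xi'$.

We claim that if the later parameters make $q_a\theta_a$ and $1/L_a$ small enough, then
\begin{equation}\label{second}
\|T_\epsilon(\chi U_v)-m(\xi')\chi U_v\|_2\le\varepsilon'
\end{equation}
for all these $\chi$ and all $\epsilon$. By Parseval's identity, the square of the left-hand side is
\[
\sum_\zeta|\widehat{U_v}(\zeta)|^2\,|m(\xi_\chi+\xi_\zeta)-m(\xi')|^2,
\]
where $\zeta$ runs over the characters of $\GG$. By \eqref{freq}, $\xi_\chi-\xi'$ is small when the later $\theta_a$ are small. By (a), a unit shift changes $\one_{S_a}$ with probability at most $2/L_a$. A shift of $z_a$ by $\pm\theta_a$ changes $\lfloor q_az_a\rfloor$ with probability at most $q_a\theta_a$. So for each basis vector $\bb$ of $\ZZ^\Gamma$,
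\[
\sum_\zeta|\widehat{U_v}(\zeta)|^2|\ex(\xi_\zeta\cdot\bb)-1|^2=\|U_v(\cdot+\iota_\epsilon\bb)-U_v\|_2^2\le\sum_{a0\preceq v}\Big(\frac2{L_a}+q_a\theta_a\Big).
\]
Thus the weights $|\widehat{U_v}(\zeta)|^2$, whose sum is at most $1$, concentrate on frequencies near $0$. Since $m$ is bounded and continuous at $\xi'$, the claim follows.

Each parameter is subject to finitely many such requirements, all imposed before it is chosen, and $q_a$ is always chosen before $\theta_a$. So all the requirements can be met. The lemma follows from \eqref{first} and \eqref{second}, with
\[
R_v:=U_v\sum_\chi\big(m(\rho_\chi)+c_0G(\rho_\chi)\big)\widehat{P_v'}(\chi)\chi.\qedhere
\]
\end{proof}

\subsection{The lower bound}
Each point of $\GG$ determines a path of $n$ words in $\mathcal V$. Start from the empty word, and pass from $v$ to $v1$ if $x_v\in S_v$ and to $v0$ otherwise. If $v$ lies on the path, then by (b) every factor in the two products in \eqref{Yv} is at least $(1+\alpha^2)^{-1}$. Since $(1+\alpha^2)^n\le e$, we get
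\[
\sum_{v\in\mathcal V}|Y_v|^2\ge|c_1|^2e^{-2}\,\Theta,\qquad\Theta:=\sum_{v\text{ on the path}}\min\{1,\widetilde{W_v}(y_v,z_v)^2\}.
\]
The pairs $(y_v,z_v)$ are independent, and whether $v$ lies on the path depends only on the pairs attached to its proper initial segments. By (c), the bound $e^{-x}\le1-x/2$ on $[0,1]$, and successive conditioning,
\[
\EE e^{-\Theta}\le(1-\alpha/40)^n.
\]
Hence, for small $\alpha$, we have $\Theta\ge n\alpha/80$ on a set of measure at least $1/2$. On this set $(\sum_v|Y_v|^2)^{1/2}\ge2c\alpha^{-1/2}$, where $c>0$ is independent of $\alpha$.

Fix a point of this set and choose the signs at random. By the Paley--Zygmund inequality, $|\sum_v\epsilon_vY_v|\ge c\alpha^{-1/2}$ with probability at least $3/16$. By the symmetry $\epsilon\mapsto-\epsilon$,
\[
\Big|\sum_vR_v+\sum_v\epsilon_vY_v\Big|\ge c\alpha^{-1/2}
\]
with probability at least $3/32$. By Fubini's theorem, there is one $\epsilon$ for which the last inequality holds on a subset of $\GG$ of measure at least $3/64$.

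By Lemma~\ref{choice}, the function inside the modulus differs from $T_\epsilon(F-1)$ by at most $1/10$ in $L^2$. So the difference is at most $1$ outside a set of measure $1/100$. Therefore
\[
\PP\big(|T_\epsilon(F-1)|\ge c\alpha^{-1/2}-1\big)\ge1/32.
\]
This contradicts \eqref{upper} when $\alpha$ is small. Hence $H$ is not of weak type $(1,1)$.

Since $H_{D_i}f\to Hf$ in $\ell^2$, the operators $H_t$ are not uniformly of weak type $(1,1)$. Since $H_{1/2}=0$, we have $|H_tf|\le O_I^2(H_sf:s>0)$ for $I=(1/2,t)$ and $t>1/2$. This gives the assertion about \eqref{slomian}.

Finally, let $\GG=\TT$ and $\iota x=\vartheta\cdot x$. Suppose that for every $F\in L^1(\TT)$ the function $\sup_t|T_\iota[m_t]F|$ is finite on a set of positive measure. These operators commute with translations and form a countable family. By Stein's maximal principle \cite{St}, the maximal operator is then of weak type $(1,1)$ on $\TT$.

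Given $t$ and a finitely supported $f$, take $F=\sum_xf(x)\one_{U-\vartheta\cdot x}$, where $U$ is an arc so short that the finitely many translates involved are disjoint. Then $T_\iota[m_t]F=H_tf(x)$ on $U-\vartheta\cdot x$ for every $x$ in the support of $H_tf$. So the $H_t$ are uniformly of weak type $(1,1)$, which is false. This completes the proof of Theorem~\ref{Thm4}. \qed

\end{document}
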